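# Sharp one-sided polynomial approximation of convex sets in Gauss space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex set $K\subset\mathbb R^n$ is defined by a universal quantifier over half-spaces. We determine how tightly its indicator can be enclosed between two polynomials of degree $k$, the gap being integrated against the standard Gaussian measure. The worst gap over all convex sets has the exact order
$$\min\Big\{1,\ \frac{n^{3/2}}{k}+\frac{n^{1/4}}{\sqrt k}\Big\},$$
uniformly in $n$ and $k$. Thus the sandwiching degree of convex sets at accuracy $\varepsilon$ is $\Theta(n^{3/2}/\varepsilon+n^{1/2}/\varepsilon^2)$. For fixed $\varepsilon$, the earlier bounds were roughly $n$ from below and $n^5$ from above. The polynomials are obtained by eliminating the quantifier with a stochastic kernel built from a value function. We also derive a sharp multivariate Chebyshev–Markov–Stieltjes inequality and a bound for testable learning.

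## 1 Introduction

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. A closed convex set with support function $h$ can be written as
$$K=\{x:\ \langle u,x\rangle-h(u)\le 0\ \text{ for all unit vectors }u\}.\tag{1}$$
We study the quantities
$$e_k(K):=\inf\Big\{\int(p^+-p^-)\,d\gamma:\ p^\pm\in\mathbb R[x]_k,\ \ p^-\le \mathbf 1_K\le p^+\text{ on }\mathbb R^n\Big\},\qquad E(n,k):=\sup_{K\text{ convex}}e_k(K).\tag{2}$$
The least $k$ with $E(n,k)\le\varepsilon$ is the *sandwiching degree* of convex sets.

The inequalities in (2) hold everywhere, so they can be integrated against any measure. By duality, $e_k(K)$ is the length of the range of $\mu(K)$ when $\mu$ is only known to share its moments up to degree $k$ with $\gamma$. For $n=1$ this is the setting of the Chebyshev–Markov–Stieltjes inequalities [18]. In high dimension, sandwiching polynomials govern pseudorandomness from limited independence [3, 6] and learning algorithms that test their own distributional assumptions [7, 15, 17].

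Without the one-sided constraints, degree $O(\sqrt n)$ suffices for any fixed accuracy, as shown by Klivans, O'Donnell and Servedio [11]. With them, the order of growth has remained open. Rubinfeld and Vasilyan [15] proved that testable learning of convex sets needs $2^{\Omega(n)}$ samples, which together with [7] forces a degree of order at least $n/\log n$. The closest earlier work is that of Klivans, Stavropoulos and Vasilyan [12]. Their upper bound, the best we know of, is of order $n^5$ up to logarithms for fixed accuracy.

**Contribution.** We determine $E(n,k)$ up to absolute constants, for all $n$ and $k$.

- (a) Degree $O(n^{3/2}/\varepsilon+n^{1/2}/\varepsilon^2)$ suffices for every convex set.
- (b) The first term is necessary, because of convex hulls of lattice points in a ball. It dominates when $\varepsilon\ge1/n$.
- (c) The second term is necessary, because of polyhedra of large Gaussian perimeter. It dominates when $\varepsilon\le 1/n$.

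Our starting point is Lasserre's treatment of sets defined with quantifiers [13]. There the quantifier is replaced by a value function, which is approximated from one side in $L_1$ by a polynomial. The dual variable is a measure with prescribed marginal, that is, a stochastic kernel from the free variable to the quantified one.

For (1), every such kernel gives a majorant of $\mathbf 1_K$: one averages the indicators of the half-spaces it selects. The kernel that picks the maximizer in the value function is exact, but it is discontinuous. We pick the maximizer at a noisy copy of $x$ instead. With noise of size $\sigma$ per coordinate, the degree needed is about $n/\sigma^2$. We show that the loss is only of order $\sigma^2\sqrt n$ in the relevant range, provided three half-spaces are selected at a time. The same selection gives the minorant and the lower bound (c).

Several tools are borrowed. The perimeter estimates, the distinction between near and far facets, and the random polyhedron in (c) come from Ball [1] and Nazarov [14]. One-sided band-limited approximation goes back to Beurling and Selberg [19], and the passage from band-limited functions to Taylor polynomials is used in [6]. Empty caps are a classical device for lattice polytopes and convex discrepancy [2, 16].

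## 2 Notation and definitions

We write $\mathbb R[x]_k$ for the polynomials of degree at most $k$. The letters $c,C$ denote positive absolute constants that may change from line to line. Throughout, $W,Z$ are independent standard Gaussian vectors in $\mathbb R^n$, and $N$ is a standard normal variable with density $\varphi$ and distribution function $\Phi$. The density of $\mathcal N(0,s^2I)$ is $g_s$, and $\gamma_s:=\mathcal N(0,(1+s^2)I)$ is the law of $W+sZ$. By dilation, $E(n,k)$ is unchanged if $\gamma$ is replaced with $\gamma_s$.

**Gaussian estimates.** We use the following facts, for $0\le s\le1$.

- (G1) If $F$ is $L$-Lipschitz, then $\Pr(F(W)\le \mathbb EF(W)-t)\le e^{-t^2/2L^2}$.
- (G2) $|\gamma_s(A)-\gamma(A)|\le s^2\sqrt n$ for every Borel set $A$, by Pinsker's inequality.
- (G3) If $K$ is convex, then $\gamma_s\{x:\operatorname{dist}(x,\partial K)\le t\}\le Cn^{1/4}t$. This is Ball's theorem [1]; see [4] for this form.
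- (G4) $\varphi(t)\le(1+\max\{t,0\})(1-\Phi(t))$ for all real $t$.
- (G5) If $p\in\mathbb R[x]_k$, then $\|p\|_{L_2(\gamma_s)}\le3^k\|p\|_{L_1(\gamma_s)}$. This follows from Hölder's inequality and hypercontractivity, $\|p\|_4\le3^{k/2}\|p\|_2$ [10].

**Band-limited functions.** The *spectrum* of a function is the support of its Fourier transform. Let $\mathcal B_R$ be the space of bounded continuous real functions with spectrum in the ball of radius $R$ about the origin. Then $\mathcal B_R\cdot\mathcal B_{R'}\subset\mathcal B_{R+R'}$. Bernstein's inequality gives $\|\partial_v^jF\|_\infty\le R^j\|F\|_\infty$ for $F\in\mathcal B_R$ and $|v|=1$.

**Selections.** A polyhedron is a set $K=\bigcap_{i\in I}H_i$, with $I$ finite and ordered and each $H_i$ a closed half-space. A *selection* is a Borel map $w\mapsto i(w)\in I$. Its *defect* at scale $s$ is
$$D(s):=\Pr\big(W+sZ\in H_{i(W)}\setminus K\big).$$
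If $J$ is a maximum of affine functions indexed by $I$, the selection *associated with* $J$ picks the first index attaining the maximum at $w$.

**The averaging kernel.** Let $0<\sigma\le1$, $X:=W+\sigma Z$ and $\tau:=\sigma\sqrt{1+\sigma^2}$. Given $X=x$, the vector $(1+\sigma^2)W$ has law $\mathcal N(x,\tau^2I)$. Let $(M_w)$ be a Borel family consisting of finitely many distinct bounded functions, and put
$$\overline M(x):=\mathbb E[M_W(x)\mid X=x]=\int g_\tau(x-y)\,M_{y/(1+\sigma^2)}(x)\,dy.\tag{3}$$
If $g_\tau$ is replaced with a function $q\in L_1$, the right-hand side is a finite sum of products $M_w\cdot(q*\mathbf 1_A)$. It differs from $\overline M$ by at most $\|g_\tau-q\|_1\max_w\|M_w\|_\infty$.

## 3 Main result

**Theorem 1.** *For all integers $n,k\ge1$,*
$$c\,\min\Big\{1,\frac{n^{3/2}}k+\frac{n^{1/4}}{\sqrt k}\Big\}\le E(n,k)\le C\,\min\Big\{1,\frac{n^{3/2}}k+\frac{n^{1/4}}{\sqrt k}\Big\}.$$

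The upper bound is proved in §3.1–3.2 and the lower bound in §3.3. We begin with three lemmas. The first says that a Gaussian kernel is nearly band-limited.

**Lemma 2.** *Let $m\le n$ and $sR\ge2\sqrt n$. There is a real Schwartz function $q$ on $\mathbb R^m$, with spectrum in the ball of radius $R$, such that $\|g_s-q\|_1\le C^ne^{-s^2R^2/32}$.*

*Proof.* By scaling let $s=1$. Take an even smooth function $\chi$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}\chi(\xi-j)=1$. Let $\psi_j$ have Fourier transform $\chi(\xi-j)e^{-\xi^2/2}$. Then
$$\|\psi_j\|_1\le C\big(\|\hat\psi_j\|_\infty+\|\hat\psi_j''\|_\infty\big)\le Ce^{-j^2/4},\qquad g_1=\sum_{j\in\mathbb Z^m}\psi_{j_1}\otimes\dots\otimes\psi_{j_m}.$$
Let $q$ be the sum of the terms with $|j|\le R/2$. It is real by symmetry, and its spectrum lies in the ball of radius $R/2+\sqrt m\le R$. The other terms have total norm at most $e^{-R^2/32}\big(C\sum_{j\in\mathbb Z}e^{-j^2/8}\big)^m$. ∎

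The next two lemmas bound the defect for two different value functions.

**Lemma 3.** *Let $J(x)=\max_i\langle a_i,x\rangle$, $\theta>0$ and $H_i=\{x:\langle a_i,x\rangle\le\theta\}$. The selection associated with $J$ satisfies*
$$D(s)\le s^2\sqrt n\ \mathbb EJ(W)/\theta.$$

*Proof.* Put $\alpha:=\langle a_{i(W)},W+sZ\rangle$ and $\beta:=J(W+sZ)$, so that $\alpha\le\beta$. Write $(W,Z)=\rho\,\Theta$ in polar coordinates in $\mathbb R^{2n}$. Both $\alpha$ and $\beta$ are positively homogeneous in $(W,Z)$. Hence the event defining $D(s)$ is $\alpha(\Theta)\le\theta/\rho<\beta(\Theta)$.

Let $f_m$ be the chi density with $m$ degrees of freedom; it is bounded by $1$. The density of $1/\rho$ at $1/x$ is $x^2f_{2n}(x)=2nf_{2n+2}(x)\le2n$. Since $\rho$ and $\Theta$ are independent and $\mathbb E\rho\ge\sqrt n$,
$$D(s)\le\frac{2n}\theta\,\mathbb E[\beta(\Theta)-\alpha(\Theta)]\le\frac{2\sqrt n}\theta\,\mathbb E[\beta-\alpha].$$
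Finally, $\mathbb E\alpha=\mathbb EJ(W)\ge0$ and $\mathbb E\beta=\sqrt{1+s^2}\,\mathbb EJ(W)$. ∎

**Lemma 4.** *Let $J(x)=\max_i(\langle u_i,x\rangle-h_i)$, where $|u_i|=1$, $h_i\le r$ and $r\ge1$. Let $H_i=\{x:\langle u_i,x\rangle\le h_i\}$ and $G(\theta):=\gamma\{J\le\theta\}$. For $0<s\le1$ and the selection associated with $J$:*

1. *$G$ is absolutely continuous, with $G'(\theta)\le1+r+|\theta|$;*
2. *$D(s)\le\mathbb EG(sN)-G(0)+s^2\sqrt n$;*
3. *if $G(0)>0$, then $\mathbb EG(sN)-G(0)\le Cs^2r^2/G(0)$.*

*Proof.* (1) This is Nazarov's argument [14]. The region $A_i:=\{x:i(x)=i\}$ is stable under translation by $\mathbb R_+u_i$, because $\langle u_j,u_i\rangle\le1$. On $A_i$ we have $J(x)=\langle u_i,x\rangle-h_i$. Integrating along lines parallel to $u_i$ and using (G4), the contribution of $A_i$ to the density of $J$ at $\theta$ is at most $(1+r+|\theta|)\,\gamma(A_i)$. Now sum over $i$.

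(2) Given $W$, the variable $\langle u_{i(W)},W+sZ\rangle-h_{i(W)}$ has the law of $J(W)+sN$. Hence $D(s)=\mathbb EG(sN)-\gamma_s(K)$, and (G2) applies.

(3) By Prékopa's theorem $G$ is log-concave. Let $\lambda\ge0$ be the right derivative of $\log G$ at $0$. Then $G(0)\lambda\le1+r$ and $G(\theta)\le G(0)e^{\lambda\theta}$. We claim that
$$G(\theta)-G(0)-G(0)\lambda\theta\le2(1+r+|\theta|)\,\lambda\theta^2 .$$
If $\lambda|\theta|\le1$, use $e^x\le1+x+x^2$ for $|x|\le1$. If $\lambda|\theta|>1$, part (1) bounds the left-hand side by $2(1+r+|\theta|)|\theta|$, which proves the claim. Put $\theta=sN$ and take expectations; the linear term has mean zero. ∎

### 3.1 Selecting three half-spaces

In §3.1–3.2 we fix $0<\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ is a sufficiently small absolute constant, and set
$$\sigma:=\min\{\varepsilon^{1/2}n^{-1/4},\ \varepsilon^{3/4}\},\qquad\delta:=\varepsilon n^{-1/4}.$$
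Since $n\varepsilon^{-3/2}$ is the geometric mean of $n^{3/2}/\varepsilon$ and $n^{1/2}/\varepsilon^2$, we have
$$\sigma^2\sqrt n\le\varepsilon,\qquad(\delta/\sigma)^4\le\varepsilon,\qquad\frac n{\sigma^2}+\frac1{\delta^2}\le2\Big(\frac{n^{3/2}}\varepsilon+\frac{n^{1/2}}{\varepsilon^2}\Big).\tag{4}$$

A single selection is not enough, since for a thin slab its defect is of order $\sigma$. The next result shows that three selections always suffice.

**Proposition 5.** *Let $K=\bigcap_{i\in I}H_i$ be a polyhedron with $\gamma(K)\ge\varepsilon$. Then $I$ can be split into at most three classes $I_j$ such that each $K_j:=\bigcap_{i\in I_j}H_i$ has a selection with $D(s)\le C\varepsilon$ for all $0<s\le2\sigma$.*

*Proof.* Write $H_i=\{\langle u_i,x\rangle\le h_i\}$ with $|u_i|=1$. Put $\ell:=\log(1/\varepsilon)$ and $r:=\sqrt\ell/10\ge1$. Empty classes are discarded throughout.

*Far facets.* The first class is $\{i:h_i>r\}$. The function $J_1(x):=\max_{h_i>r}\langle u_i/h_i,x\rangle$ is $(1/r)$-Lipschitz, and $\gamma\{J_1\le1\}\ge\varepsilon$. By (G1), $\mathbb EJ_1(W)\le1+\sqrt{2\ell}/r\le16$. Lemma 3 and (4) give $D(s)\le64\varepsilon$.

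*Near facets.* Define $J$, $G$ and $i(\cdot)$ as in Lemma 4, using the indices with $h_i\le r$. Put
$$\theta_0:=2\sigma\sqrt{2\ell}\le1,\qquad S:=\{0<J\le\theta_0\}.$$
We have $\Pr(sN>\theta_0)\le\varepsilon$. If $\gamma(S)\le\varepsilon$, Lemma 4(2) gives $D(s)\le6\varepsilon$, and the near facets form a single class. Assume from now on that $\gamma(S)>\varepsilon$.

We first find a direction correlated with many active normals. Let $\pi$ be the law of $i(W)$ conditioned on $W\in S$. Choose a unit vector $v$ maximizing $\sum_i\pi_i|\langle u_i,v\rangle|$, and call the maximum $2\kappa$. The function
$$f(x):=\sum_i\pi_i\max\{\langle u_i,x\rangle-r-1,\ 0\}$$
is $2\kappa$-Lipschitz and vanishes on $S$. Moreover,
$$\mathbb Ef(W)\ge\Pr(N\ge r+2)\ge ce^{-r^2}=c\,\varepsilon^{1/100}.$$
By (G1), $\kappa\ge\mathbb Ef(W)/\sqrt{8\ell}\ge\varepsilon^{1/50}$.

The indices with $|\langle u_i,v\rangle|\ge\kappa$ have $\pi$-mass at least $\kappa$. Therefore the set
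$$S':=\{x\in S:\ |\langle u_{i(x)},v\rangle|\ge\kappa,\ \ |\langle x,v\rangle|\le2\sqrt\ell\}$$
satisfies $\gamma(S')\ge\kappa\varepsilon-2\varepsilon^2\ge\kappa\varepsilon/2$.

Split the near facets into $I_+:=\{i:\langle u_i,v\rangle\ge0\}$ and its complement $I_-$. Let $J_\pm$ and $G_\pm$ be the corresponding functions. We show that both resulting polyhedra are fairly large.

Fix a line $z+\mathbb Rv$ with $z\perp v$. On it $J$ is convex, and $\langle u_{i(x)},v\rangle$ is a subgradient at $x$. So $S'$ meets the line in a set of length at most $2\theta_0/\kappa$.

If $z+tv\in S'$, then $J_+(z+t'v)\le\theta_0$ for all $t'\le t$, and $J_-(z+t'v)\le\theta_0$ for all $t'\ge t$. By (G4), for either sign,
$$\varphi(t)\le(1+2\sqrt\ell)\,\Pr\big(J_\pm(z+Nv)\le\theta_0\big).$$
Integrating over $t$ and then over $z$ gives
$$\frac{\kappa\varepsilon}2\le\gamma(S')\le\frac{2\theta_0}\kappa(1+2\sqrt\ell)\,G_\pm(\theta_0).$$
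As $\sigma\le\varepsilon^{3/4}$, it follows that $G_\pm(\theta_0)\ge c\,\varepsilon^{0.29}/\ell\ge2\varepsilon^{1/3}$. By Lemma 4(1),
$$G_\pm(0)\ge2\varepsilon^{1/3}-(2+r)\theta_0\ge\varepsilon^{1/3}.$$
Parts (2) and (3) of Lemma 4 now bound the defect of each of the two classes by $C\sigma^2\ell\,\varepsilon^{-1/3}+4\varepsilon\le C\varepsilon$. ∎

### 3.2 Construction of the polynomials

**Proposition 6.** *If $k\ge C(n^{3/2}/\varepsilon+n^{1/2}/\varepsilon^2)$, then $E(n,k)\le C\varepsilon$.*

*Proof.* We work with the law $\gamma_\sigma$ of $X=W+\sigma Z$. Every convex set lies between two polyhedra whose measures differ by at most $\varepsilon$, the inner one possibly empty. So it suffices to treat a polyhedron $K\neq\mathbb R^n$.

If $\gamma(K)<\varepsilon$, we take $p^-=0$ and move all facets outwards until the measure equals $\varepsilon$. By (G2) it then suffices to find a majorant for the enlarged set. We may thus assume $\gamma(K)\ge\varepsilon$ and apply Proposition 5.

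Let $\{\zeta_{j,w}\le0\}$ be the half-space selected at $w$ in class $j$, where $\zeta_{j,w}$ is affine with unit gradient. Let $P_w\supset K$ be the intersection of these half-spaces. Let $V_w$ be the span of their normals, so that $\dim V_w\le3$.

*Step 1: a majorant and a minorant for each $w$.* Let $\vartheta$ be the probability density on $\mathbb R$ proportional to $(\sin(t/8)/t)^8$. It is even and has spectrum in $[-1,1]$. Put
$$\Psi(t):=\int_t^\infty\vartheta,\qquad\omega:=C\,\vartheta*(1+|\cdot|)^{-6}.$$
Both functions belong to $\mathcal B_1$. For a suitable choice of the constant in $\omega$,
$$|\Psi(t)-\mathbf 1_{t\le0}|\le\omega(t)\le C(1+|t|)^{-6}.$$
Define
$$A_w:=\prod_j\Psi(\zeta_{j,w}/\delta),\qquad\Omega_w:=\sum_j\omega(\zeta_{j,w}/\delta).$$
These functions lie in $\mathcal B_{3/\delta}$ and satisfy $|A_w-\mathbf 1_{P_w}|\le\Omega_w$.

Let $\xi_1,\xi_2,\xi_3$ have density $\vartheta$, and let $Z'$ be a standard Gaussian vector, all independent of each other and of $(W,Z)$. Let $\xi_w\in V_w$ have coordinates $\xi_1,\dots,\xi_{\dim V_w}$ in a fixed orthonormal basis of $V_w$. Let $Z'_w$ be the projection of $Z'$ onto $V_w^\perp$. Put
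$$b_w(x):=\Pr(x+\sigma Z'_w+\delta\xi_w\notin K).$$
If $x\notin K$, convexity prevents $x+y$ and $x-y$ from both lying in $K$. The perturbation is symmetric, so $\mathbf 1_{K^c}\le2b_w$.

Now set
$$M_w:=A_w+\Omega_w,\qquad m_w:=A_w-\Omega_w-2M_wb_w.$$
Since $\mathbf 1_K=\mathbf 1_{P_w}-\mathbf 1_{P_w}\mathbf 1_{K^c}$, we obtain
$$m_w\le\mathbf 1_K\le M_w,\qquad M_w-m_w\le6\,\Omega_w+2\,\mathbf 1_{P_w}b_w.\tag{5}$$
Averaging as in (3) gives $\overline m\le\mathbf 1_K\le\overline M$ everywhere, and
$$\int(\overline M-\overline m)\,d\gamma_\sigma=\mathbb E\,(M_W-m_W)(X).$$

*Step 2: $\mathbb E\,\Omega_W(X)\le C\varepsilon$.* Fix $j$ and write $\zeta:=\zeta_{j,W}(X)$. If $-t<\zeta\le0$, then either $X$ lies in the selected half-space but not in $K_j$, or $X$ is within distance $t$ of $\partial K_j$. By Proposition 5 and (G3),
$$\Pr(-t<\zeta\le0)\le C(\varepsilon+n^{1/4}t).$$
Given $W$, we have $\zeta=\zeta_{j,W}(W)+\sigma N$. For $t\le\sigma$ and $|y|\le\sigma/t$ we have $\varphi(y)\le e^{3/2}\varphi(y-t/\sigma)$. Hence
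$$\Pr(0<\zeta\le t)\le e^{3/2}\Pr(-t<\zeta\le0)+\Pr(|N|>\sigma/t).$$
It follows that
$$\Pr(|\zeta|\le t)\le C\big(\varepsilon+n^{1/4}t+(t/\sigma)^4\big),$$
and this bound is trivial for $t>\sigma$. Therefore, by (4),
$$\mathbb E\,\omega(\zeta/\delta)\le C\sum_{l\ge0}2^{-6l}\Pr(|\zeta|\le2^l\delta)\le C\varepsilon.$$

*Step 3: $\mathbb E\,\mathbf 1_{P_W}(X)\,b_W(X)\le C\varepsilon$.* Put $X':=X+\sigma Z'_W$. The set $P_W$ is invariant under translations in $V_W^\perp$, so $X\in P_W$ if and only if $X'\in P_W$. The expectation is therefore at most
$$\Pr(X'\in P_W\setminus K)+\Pr\big(\operatorname{dist}(X',\partial K)\le\delta\,|(\xi_1,\xi_2,\xi_3)|\big).$$
Given $W$, the vector $X'-W$ is Gaussian with variance $\sigma^2$ on $V_W$ and $2\sigma^2$ on $V_W^\perp$. Its density is at most $2^{3/2}g_{\sqrt2\sigma}$. So, at the cost of a factor $2^{3/2}$, we may replace $X'$ with $W+\sqrt2\sigma Z$. The first probability is then at most $C\varepsilon$ by Proposition 5. The second is at most $Cn^{1/4}\delta=C\varepsilon$ by (G3).

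Steps 2 and 3, with (5), give $\int(\overline M-\overline m)\,d\gamma_\sigma\le C\varepsilon$.

*Step 4: passage to polynomials.* Let $R:=C_1(\sqrt n/\sigma+1/\delta)$, with $C_1\ge3$ a large absolute constant. By (4), $\sigma R\ge C_1(\sqrt n+\varepsilon^{-1/4})$. So for every $s\ge\sigma$ the error in Lemma 2 is at most $\varepsilon$.

Use that lemma to replace the Gaussian density on $V_w^\perp$ in $b_w$, and the density $g_\tau$ in (3). The new $b_w$ lies in $\mathcal B_{2R}$ and the new $m_w$ in $\mathcal B_{3R}$. We obtain $F^\pm\in\mathcal B_{4R}$ with
$$\|F^+-\overline M\|_\infty+\|F^--\overline m\|_\infty\le C\varepsilon,\qquad\|F^\pm\|_\infty\le C.$$

Let $k\ge(16eR)^2$ be even, and let $T^\pm$ be the Taylor polynomial of $F^\pm$ of degree $k-1$ at the origin. By Bernstein's inequality,
$$|F^\pm(x)-T^\pm(x)|\le Q(x):=C\,(4R|x|)^k/k!,$$
and $Q$ is a polynomial of degree $k$. Since $k\ge n$, we have $\mathbb E|X|^k\le(4k)^{k/2}$. Since also $k\ge1/\varepsilon$,
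$$\int Q\,d\gamma_\sigma\le C\big(8eR/\sqrt k\big)^k\le C2^{-k}\le C\varepsilon.$$
The polynomials $p^\pm:=T^\pm\pm(Q+C\varepsilon)$ enclose $\mathbf 1_K$ with gap at most $C\varepsilon$. By (4), $R^2\le C(n^{3/2}/\varepsilon+n^{1/2}/\varepsilon^2)$. ∎

To obtain the upper bound of Theorem 1, take $\varepsilon$ to be a large constant multiple of $n^{3/2}/k+n^{1/4}/\sqrt k$. If this exceeds $\varepsilon_0$, use the trivial bound $E(n,k)\le1$.

### 3.3 Lower bounds

Both lower bounds test polynomials against measures that have almost no low frequencies.

**Lemma 7.** *Let $0\le\sigma\le1$, and let $g$ be the density of $\gamma_\sigma$. Let $\nu$ be a signed measure whose variation on unit balls is uniformly bounded, and suppose that $\|\nu*g_{1/\sqrt2}\|_\infty\le\eta$. Then*
$$\Big|\int p\,g\,d\nu\Big|\le5^k\eta\,\|p\|_{L_1(\gamma_\sigma)}\qquad\text{for all }p\in\mathbb R[x]_k.$$

*Proof.* The Ornstein–Uhlenbeck operator of $\gamma_\sigma$ with correlation $1/\sqrt2$ multiplies Hermite components of degree $j$ by $2^{-j/2}$. So $p$ is the image of a polynomial $\tilde p$ with $\|\tilde p\|_2\le2^{k/2}\|p\|_2$. With $s^2=(1+\sigma^2)/2$, this reads
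$$p(x)g(x)=\int\tilde p(y)\,g_s(x-y/\sqrt2)\,d\gamma_\sigma(y).$$
Since $s\ge1/\sqrt2$, we have $\|\nu*g_s\|_\infty\le\eta$. Integrate against $\nu$, then use (G5) and $3\sqrt2\le5$. ∎

**Proposition 8.** *For all $n,k\ge1$ we have $E(n,k)\ge c\min\{1,n^{3/2}/k\}$.*

*Proof.* Let $R:=C_2\sqrt{k+n}$ with $C_2$ large, and let $B_R$ be the ball of radius $R$. By the Minkowski–Hlawka theorem [8], there is a lattice $L^*$ of covolume at most $\operatorname{vol}(B_R)$ whose nonzero vectors have length at least $R$. Let
$$L:=\{x:\langle x,\xi\rangle\in2\pi\mathbb Z\text{ for all }\xi\in L^*\}.$$
Its covolume satisfies $\det L\ge(2\pi)^n/\operatorname{vol}(B_R)$. Since $\operatorname{vol}(B_\rho)\le(C\rho/\sqrt n)^n$, the radius $\rho:=cn/R$ satisfies $\operatorname{vol}(B_\rho)\le\frac12\det L$.

For $z\in\mathbb R^n/L$, let $\lambda_z$ put mass $\det L$ at each point of $L+z$, and let $\mu_z:=g_1\lambda_z$. A packing argument shows that $L^*$ has at most $(2j+1)^n$ points in $B_{jR}$. By Poisson summation,
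$$\|(\lambda_z-dx)*g_{1/\sqrt2}\|_\infty\le\sum_{\xi\in L^*\setminus\{0\}}e^{-|\xi|^2/4}\le e^{-R^2/8}.$$
Lemma 7 gives, for every nonnegative $p\in\mathbb R[x]_k$,
$$\int p\,d\mu_z\le(1+e^{-R^2/16})\int p\,d\gamma.\tag{6}$$

Let $B$ be the closed ball of radius $\sqrt n$, let $K_z:=\operatorname{conv}((L+z)\cap B)$, and take $z$ uniformly at random. Then $\mu_z(K_z)=\mu_z(B)$, and its mean is $\gamma(B)$.

Put $t:=\min\{\rho^2/(2\sqrt n),1/2\}$, and let $\sqrt n-t\le|x|\le\sqrt n$. The cap $\{y\in B:\langle y,x\rangle\ge|x|^2\}$ lies in the ball of radius $\rho$ about $x$. So it misses $L+z$ with probability at least $1/2$, and in that case $x\notin K_z$. The chi density $f_n$ is bounded below on $[\sqrt n-\frac12,\sqrt n]$ by an absolute constant. Hence $\mathbb E\,\gamma(B\setminus K_z)\ge ct$, and some $z$ satisfies
$$\mu_z(K_z)\ge\gamma(K_z)+ct.$$

Applying (6) to a majorant of $\mathbf 1_{K_z}$ gives $e_k(K_z)\ge ct/2-e^{-R^2/16}$. As $t\ge c\min\{1,n^{3/2}/R^2\}$, the last term is negligible when $C_2$ is large. ∎

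If $k\le C_3n^{5/2}$, then $n^{1/4}/\sqrt k\le\sqrt{C_3}\,n^{3/2}/k$, and Proposition 8 already gives the lower bound of Theorem 1. The next result covers the remaining range.

**Proposition 9.** *There is an absolute constant $C_3$ such that $E(n,k)\ge c\,n^{1/4}/\sqrt k$ whenever $k\ge C_3n^{5/2}$.*

*Proof.* *A concentrated value function.* We first find $J(x)=\max_{i\le M}\langle a_i,x\rangle$ and an interval $\mathcal I\subset[cn^{1/4},\infty)$ of length at most $Cn^{-1/4}$ such that
$$\tfrac12\le|a_i|\le2,\qquad\mathbb EJ(W)\le Cn^{1/4},\qquad\gamma\{J\in\mathcal I\}\ge c.\tag{7}$$
For bounded $n$, take $J(x)=x_1$ and $\mathcal I=[1,2]$.

For large $n$, take $M=\lceil e^{\sqrt n}\rceil$ independent vectors $a_i\sim\mathcal N(0,I/n)$. Jointly in $(a_i)$ and $W$, the variable $J(W)$ has the law of $n^{-1/2}|W|\,N_M$. Here $N_M$ is the maximum of $M$ independent standard normal variables, independent of $W$. It has mean of order $\sqrt{\log M}$ and variance at most $C/\log M$ [5].

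Thus $|J(W)-\mathbb EN_M|\le Cn^{-1/4}$ with probability at least $0.9$. By Markov's inequality, the last condition in (7) holds with probability at least $0.8$ over the $a_i$. The first fails with probability at most $2Me^{-cn}$. It implies the second, since then $\mathbb EJ(W)\le2\sqrt{2\log M}$.

*Parameters.* Put
$$R:=C_4\sqrt k,\qquad\lambda:=4R,\qquad\beta:=n^{1/4}/\lambda,\qquad\sigma:=c_1n^{-1/4}\sqrt\beta.$$
We choose $C_4\ge1$ large, then $c_1\le1$ small, and finally $C_3$ large. Note that
$$\sigma^2\sqrt n=c_1^2\beta,\qquad\sigma\lambda=c_1\beta^{-1/2},\qquad1/\beta\ge n\sqrt{C_3}.$$

*An oscillating test function.* Let $X=W+\sigma Z$ and $\zeta:=\langle a_{i(W)},X\rangle$, using the selection associated with $J$. Then $\zeta$ has the law of $J(W)+\sigma|a_{i(W)}|N$. Its density $f$ is a mixture of normal densities with standard deviations in $[\sigma/2,2\sigma]$, so $\|f'''\|_1\le C\sigma^{-3}$.

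By (7), $\zeta$ lies within $2\sigma$ of $\mathcal I$ with probability at least $c$. Hence there is $\theta\ge cn^{1/4}$ with $f(\theta)\ge c_2n^{1/4}$, where $c_2$ does not depend on $c_1$, $C_3$ or $C_4$.

Let $K:=\{J\le\theta\}$ and $U:=\sin(\lambda(\theta-\zeta))$. Three integrations by parts give
$$\mathbb E[U\mathbf 1_{\zeta\le\theta}]=\int_0^\infty\sin(\lambda t)f(\theta-t)\,dt\ge\frac{f(\theta)}\lambda-\frac{2\|f'''\|_1}{\lambda^3}\ge c_2\beta-Cc_1^{-3}\beta^{3/2}.$$
By Lemma 3, the events $\{\zeta\le\theta\}$ and $\{X\in K\}$ differ by an event of probability at most $Cc_1^2\beta$. So the function $F(x):=\mathbb E[U\mid X=x]$ satisfies
$$|F|\le1,\qquad\int_KF\,d\gamma_\sigma\ge c_2\beta/2.\tag{8}$$

*Near orthogonality to polynomials.* The function $F$ has the form (3), with
$$M_w(x)=\sin\big(\lambda(\theta-\langle a_{i(w)},x\rangle)\big).$$
Replace $g_\tau$ with the function of Lemma 2 for the radius $R$. This gives $\tilde F$ with
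$$\|F-\tilde F\|_\infty\le C^ne^{-c_1^2/(512\beta)}\le\beta^2.$$
Since $\lambda|a_i|\ge2R$, the spectrum of $\tilde F$ lies in $\{|\xi|\ge R\}$. Applying Lemma 2 to $g_{1/\sqrt2}$ with radius $R/2$ therefore gives
$$5^k\|\tilde F*g_{1/\sqrt2}\|_\infty\le2\cdot5^kC^ne^{-R^2/256}\le e^{-k}\le\beta^2.$$
By Lemma 7, $|\int pF\,d\gamma_\sigma|\le2\beta^2\|p\|_{L_1(\gamma_\sigma)}$ for all $p\in\mathbb R[x]_k$.

If $\|p-\mathbf 1_K\|_{L_1(\gamma_\sigma)}\le1$, then $\|p\|_{L_1(\gamma_\sigma)}\le2$, and (8) yields
$$\|p-\mathbf 1_K\|_{L_1(\gamma_\sigma)}\ge c_2\beta/2-4\beta^2\ge c_2\beta/4.$$
Taking $p=p^+$ proves the proposition, and completes the proof of Theorem 1. ∎

Proposition 9 does not use the one-sided constraints. The term $n^{1/4}/\sqrt k$ is thus already forced by ordinary $L_1$ approximation in the range where it dominates.

## 4 Extensions

Write $\Delta(n,k):=\min\{1,\ n^{3/2}/k+n^{1/4}/\sqrt k\}$.

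### 4.1 Measures with Gaussian moments

Let $\mathcal M_k$ be the set of probability measures on $\mathbb R^n$ whose moments up to degree $k$ are those of $\gamma$. It contains every positive cubature formula of degree $k$ for $\gamma$, and every $k$-wise independent family of standard Gaussians.

**Corollary 10.** *With $K$ ranging over the Borel convex sets,*
$$c\,\Delta(n,k)\le\sup_{\mu\in\mathcal M_k}\ \sup_K|\mu(K)-\gamma(K)|\le C\,\Delta(n,k).$$

*Proof.* Integrating $p^-\le\mathbf 1_K\le p^+$ gives $|\mu(K)-\gamma(K)|\le e_k(K)$.

For the converse, every nonzero nonnegative polynomial has a positive Gaussian integral. So the moments of $\gamma$ lie in the interior of the moment cone. Under this condition, Isii's duality theorem [9] states that
$$\sup_{\mu\in\mathcal M_k}\int f\,d\mu=\inf\Big\{\int p\,d\gamma:\ p\in\mathbb R[x]_k,\ p\ge f\Big\}$$
for bounded Borel $f$. Taking $f=\pm\mathbf 1_K$ gives $e_k(K)=\sup_\mu\mu(K)-\inf_\mu\mu(K)$. The sets constructed in §3.3 are polyhedra, hence Borel, so the lower bound follows. ∎

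### 4.2 Approximation by a single inequality

Let $K=\{x:f(x,y)\le0\text{ for all }y\in Y\}$, where each $f(\cdot,y)$ is convex. The index set $Y$ is arbitrary, so robust linear constraints and linear matrix inequalities of any size are included. The polynomials of Theorem 1 give
$$\{p^->0\}\subset K\subset\{p^+\ge1\}.$$
On the difference of the two extreme sets we have $p^+-p^-\ge1$, so this difference has Gaussian measure at most $C\Delta(n,k)$. We thus obtain inner and outer approximations of the type considered in [13], with a degree that is polynomial in $n$ and does not depend on the description of $K$.

### 4.3 Testable learning

Consider the sets $\{x\in\mathbb R^d:Ax\in K\}$, where $K\subset\mathbb R^n$ is Borel and convex and $A$ has $n$ orthonormal rows. Let $k=C(n^{3/2}/\varepsilon+n^{1/2}/\varepsilon^2)$. The polynomials $p^\pm(Ax)$ enclose such a set with gap at most $\varepsilon/4$, whatever the ambient dimension $d$.

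By (G5), their $L_2$ norms are at most $2\cdot3^k$. There are at most $(d+1)^k$ normalized Hermite polynomials of degree at most $k$, and the absolute values of the coefficients of each sum to at most $k!$. Hence the coefficients of $p^\pm(Ax)$ have $\ell_1$ norm at most $(12dk)^k$.

Consequently, a distribution whose moments up to degree $k$ are within $\eta:=\frac\varepsilon4(12dk)^{-k}$ of the Gaussian ones gives each of these sets its Gaussian measure up to $\varepsilon/2$. By [7, Theorem 4.5], in the form recalled in [17], this property implies testable learning with excess error $\varepsilon$ in time $O((2dk)^k\eta^{-2})+d^{O(k)}$.

**Corollary 11.** *Convex sets in $\mathbb R^d$ that depend on $n$ directions are testably learnable with respect to the standard Gaussian measure, with excess error $\varepsilon$, in time $(dk)^{O(k)}$, where $k=O(n^{3/2}/\varepsilon+n^{1/2}/\varepsilon^2)$.*

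## 5 Conclusion

The sandwiching degree of convex sets in Gauss space is of order $n^{3/2}/\varepsilon+n^{1/2}/\varepsilon^2$ for all $n$ and all $\varepsilon$ below an absolute constant. For fixed accuracy, this is a factor $n$ above the degree that suffices for ordinary approximation. The first term is the cost of locating the active half-spaces, and the second is the cost of resolving the jump across them.

The constants have not been optimized. The theorem concerns the degree of the polynomials only: we have not bounded the degree of sum-of-squares certificates for the inequalities in (2), which would be needed to compute them by the semidefinite programs of [13]. That question, and the analogous problem for other reference measures, are left open.

## References

1. K. Ball, The reverse isoperimetric problem for Gaussian measure, *Discrete Comput. Geom.* 10 (1993), 411–420.
2. I. Bárány, D. G. Larman, The convex hull of the integer points in a large ball, *Math. Ann.* 312 (1998), 167–181.
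3. L. Bazzi, Polylogarithmic independence can fool DNF formulas, *SIAM J. Comput.* 38 (2009), 2220–2272.
4. V. Bentkus, On the dependence of the Berry–Esseen bound on dimension, *J. Statist. Plann. Inference* 113 (2003), 385–402.
5. S. Chatterjee, *Superconcentration and Related Topics*, Springer, 2014.
6. I. Diakonikolas, D. M. Kane, J. Nelson, Bounded independence fools degree-2 threshold functions, FOCS 2010; arXiv:0911.3389.
7. A. Gollakota, A. R. Klivans, P. K. Kothari, A moment-matching approach to testable learning and a new characterization of Rademacher complexity, STOC 2023; arXiv:2211.13312.
8. P. M. Gruber, C. G. Lekkerkerker, *Geometry of Numbers*, 2nd ed., North-Holland, 1987.
9. K. Isii, On sharpness of Tchebycheff-type inequalities, *Ann. Inst. Statist. Math.* 14 (1962), 185–197.
10. S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.
11. A. R. Klivans, R. O'Donnell, R. A. Servedio, Learning geometric concepts via Gaussian surface area, FOCS 2008.
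12. A. R. Klivans, K. Stavropoulos, A. Vasilyan, Sandwiching polynomials for geometric concepts with low intrinsic dimension, arXiv:2602.24178 (2026).
13. J. B. Lasserre, Tractable approximations of sets defined with quantifiers, *Math. Program.* 151 (2015), 507–527; arXiv:1410.7187.
14. F. Nazarov, On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure, in *Geometric Aspects of Functional Analysis*, Lecture Notes in Math. 1807, Springer, 2003, 169–187.
15. R. Rubinfeld, A. Vasilyan, Testing distributional assumptions of learning algorithms, STOC 2023.
16. W. M. Schmidt, Irregularities of distribution IX, *Acta Arith.* 27 (1975), 385–396.
17. L. Slot, S. Tiegel, M. Wiedmer, Testably learning polynomial threshold functions, arXiv:2406.06106 (2024).
18. G. Szegő, *Orthogonal Polynomials*, 4th ed., American Mathematical Society, 1975.
19. J. D. Vaaler, Some extremal functions in Fourier analysis, *Bull. Amer. Math. Soc.* 12 (1985), 183–216.
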